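\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\area}{Area}
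\DeclareMathOperator{\vol}{vol}

\title{The widths of a surface are symplectic capacities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Almgren--Pitts widths of a compact Riemannian surface are monotone under symplectic embeddings of disk cotangent bundles that commute with time reversal. This follows from an exact formula: twice the $p$-width is a max-min-max value of the area of real pseudoholomorphic curves in the disk cotangent bundle. The formula holds for every metric and every topological type, with or without boundary. It makes the volume spectrum a real counterpart of the ECH capacities, and it gives obstructions to equivariant symplectic embeddings.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

There are two quite different ways to ask how large a Riemannian surface is. We can move a family of curves across it and ask how long the longest curve has to be. We can also pass to its phase space, the four-dimensional region of covectors of length less than one, and ask what fits inside by a symplectic map. Both questions go back to Gromov \cite{Gromov88,Gromov85}. The first leads to the {\bf $p$-widths} $\omega_1\le\omega_2\le\cdots$, which form the {\bf volume spectrum}; see also \cite{Guth,MN17}. The second leads to symplectic capacities, and in dimension four to the ECH capacities $c_p^{\mathrm{ECH}}$ of Hutchings \cite{Hutchings11}.

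The two sequences behave alike. Each has a Weyl law \cite{LMN,CGHR}, and the two laws have parallel applications to generic density \cite{IMN,Irie}; see \cite{Wormleighton} for further discussion. The known values are also close. Chodosh--Mantoulidis \cite{CM} found $\omega_p=2\pi\lfloor\sqrt p\rfloor$ for the round sphere, and Ferreira--Ramos \cite{FR} found $c_p^{\mathrm{ECH}}=4\pi\lfloor\sqrt p\rfloor$ for its phase space. For a flat torus, $c_p^{\mathrm{ECH}}$ is the least perimeter of a convex lattice polygon with $p+1$ lattice points \cite{Hutchings11}. Sun \cite{Sun} recently proved that $2\omega_p$ is the least perimeter of such a polygon that is symmetric about the origin and has at least $p+1$ lattice points. These results were obtained by unrelated methods.

We show that there is a general reason for the resemblance. The widths are themselves symplectic capacities, provided that one keeps track of the symmetry that reverses time.

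Throughout, $(M,g)$ is a compact connected Riemannian surface with smooth, possibly empty, boundary. It need not be orientable. A null-homologous relative mod $2$ cycle in $M$ is a set of finite perimeter up to complement. Its mass is the perimeter in the interior of $M$, and the flat topology is that of $L^1$ convergence. The choice between a set and its complement defines a double cover of the cycle space, with characteristic class $\lambda$. A $p$-sweepout is a continuous family of cycles, parametrized by a finite complex and without concentration of mass, on which $\lambda^p\ne0$. The width $\omega_p(M,g)$ is the infimum of the maximal mass of a $p$-sweepout.

Let
\[
D^*M=\{(q,\xi)\in T^*(\operatorname{int}M):|\xi|_g<1\},\qquad \sigma(q,\xi)=(q,-\xi),
\]
with the canonical symplectic form $\Omega$. The involution $\sigma$ satisfies $\sigma^*\Omega=-\Omega$. A symplectic manifold with such an involution is called {\bf real}, and so is an embedding that commutes with the involutions.

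\begin{theorem}\label{thm:monotone}
If there is a real symplectic embedding $D^*M_1\to D^*M_2$, then
\[
\omega_p(M_1,g_1)\le\omega_p(M_2,g_2)\qquad\text{for every }p\ge1.
\]
\end{theorem}

Such an embedding need not respect the cotangent fibers, and the map it induces from $M_1$ to $M_2$ may stretch some curves and shrink others. We prove the theorem by describing $\omega_p$ without reference to length. For a real symplectic four-manifold $X$ we set
\[
c_p(X)=\sup_{J}\ \inf_{\{C_x\}}\ \sup_x\int_{C_x}\Omega .
\]
Here $J$ runs over tame almost complex structures for which $\sigma$ is antiholomorphic, and $\{C_x\}$ runs over families of $\sigma$-invariant $J$-holomorphic curves whose real points detect $\lambda^p$. Definition \ref{def:cap} gives the details. It is modeled on the max-min capacities of McDuff--Siegel \cite{McDuffSiegel} and Hutchings \cite{Hutchings22}, with sweepouts in place of point constraints. The numbers $c_p$ are monotone under real symplectic embeddings by definition, so Theorem \ref{thm:monotone} follows from our main theorem.

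\begin{theorem}\label{thm:main}
For every compact connected Riemannian surface $(M,g)$ and every $p\ge1$,
\begin{equation}\label{eq:main}
c_p(D^*M)=2\,\omega_p(M,g).
\end{equation}
\end{theorem}

For single loops, the relation between length and symplectic invariants of cotangent bundles is classical; see for example \cite{AS}. Capacities for real symplectic manifolds, defined by Hamiltonian orbits or chords, appear in \cite{LiuWang,KKK}. The difficulty with the widths is that the curves in a sweepout are born, reconnect and cancel, so the corresponding holomorphic curves have arbitrary and changing topology.

\subsection{Idea of the proof}

When $g$ is analytic, a thin tube $N_r=\{|\xi|<r\}$ carries the complex structure of Guillemin--Stenzel and Lempert--Sz\H{o}ke. For a real holomorphic curve in the tube, the ratio $\area(C\cap N_r)/r$ increases with $r$ and starts from twice the length of the real part. This gives $c_p\ge2\omega_p$. An inequality of the same kind is used by Cieliebak--Latschev \cite{CL}.

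For the other inequality we must produce many curves of small area for an arbitrary $J$. We realize the surface as the real locus of a projective surface $Z$, and replace an almost optimal sweepout by a family of real algebraic curves of large degree. These curves have large total area, but their area in a thin tube is governed by their real length. We then shrink $(D^*M,J)$ along the fibers and insert it in $Z$ as the tube $N_\tau$, with $\tau$ very small.

The main observation is that real curves for the new structure stay close to algebraic curves away from the real locus, whatever has been inserted. As $\tau\to0$ they could only acquire a boundary on the real locus, and the symmetry forces this boundary to vanish. A degree argument then shows that the family persists. Finally, the area ratio is still monotone for $r\ge\tau$, which carries the sharp area bound from a fixed scale down to $N_\tau$.

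\subsection{Applications}

The first application says that the widths are dynamical invariants. For a closed surface, each metric $g$ defines a contact form $\alpha_g$ on the bundle $SM=(T^*M\setminus0)/\R_+$, whose Reeb flow is the geodesic flow.

\begin{corollary}\label{cor:contact}
Let $M$ be closed, and let $\psi_t$ be a contact isotopy of $SM$ that starts at the identity and commutes with $\sigma$. If $\psi_1^*\alpha_{g_2}=f\alpha_{g_1}$ with $f\ge1$, then $\omega_p(M,g_1)\le\omega_p(M,g_2)$ for all $p$. If $f=1$, the two volume spectra coincide.
\end{corollary}

The intermediate contact forms are not required to come from metrics, or even to be fiberwise convex.

The second application compares the widths with ECH capacities. Let
\[
E(a,b)=\{z\in\C^2:\pi|z_1|^2/a+\pi|z_2|^2/b<1\},
\]
with complex conjugation as its involution.

\begin{corollary}\label{cor:ech}
If a finite disjoint union $X$ of ellipsoids has a real symplectic embedding in $D^*M$, then $c_p^{\mathrm{ECH}}(X)\le2\,\omega_p(M,g)$ for all $p$.
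\end{corollary}

This obstruction sees the symmetry. When $M$ is the flat unit disk, $D^*M$ is the Lagrangian bidisk studied by Ramos \cite{Ramos}.

\begin{corollary}\label{cor:bidisk}
For $2<a<3\sqrt3/2$, the ellipsoid $E(a,2a)$ embeds symplectically in the Lagrangian bidisk, but has no real symplectic embedding in it.
\end{corollary}

Third, by \cite{LMN,CM} and \eqref{eq:main},
\[
\lim_{p\to\infty}c_p(D^*M)^2/p=4\pi\area(M)=4\vol(D^*M).
\]
Thus the Weyl law for the volume spectrum of surfaces has exactly the form of the ECH Weyl law, including the constant. It holds in every genus, although Beiner \cite{Beiner} has shown that ECH capacities become infinite for closed oriented surfaces of genus at least two. Lastly, Theorem \ref{thm:main} gives a short new proof of the lower bound in Sun's formula, in which his polygons appear as Newton polygons.

\subsection{Organization of the paper}
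Section \ref{S:def} defines the capacities. Section \ref{S:lower} proves the lower bound in \eqref{eq:main}. Section \ref{S:alg} constructs the algebraic sweepouts, and Section \ref{S:upper} uses them to prove the upper bound. The applications are proved in Section \ref{S:app}. Cohomology of spaces is \v{C}ech cohomology with $\Z_2$ coefficients.

\section{Holomorphic sweepouts}\label{S:def}

\subsection{The capacities}

Let $(X,\Omega,\sigma)$ be a real symplectic four-manifold without boundary. For an invariant open set $U$, let $U_\R$ be the fixed set of $\sigma$ in $U$. A smooth almost complex structure $J$ on $U$ is {\bf admissible} if it is tamed by $\Omega$, anticommutes with $d\sigma$, and is integrable near $U_\R$.

A {\bf real curve} in $U$ is an invariant set $C$ that is the image of a proper $J$-holomorphic map which is injective off a discrete set. The domain may be empty or disconnected. We regard $C$ as a current of multiplicity one, so that $\sigma_\#C=-C$, and we use the weak topology of currents. The area $\cA(C)=\int_C\Omega$ is lower semicontinuous. When the components are allowed positive integer multiplicities, we speak of a {\bf holomorphic cycle}.

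Near a point of $U_\R$ there are holomorphic coordinates in which $\sigma$ is conjugation. There a real curve has a {\bf local equation}: a reduced holomorphic function $P$, real on $\R^2$, whose zero set is $C$. Two local equations differ by a nowhere vanishing factor. If $C_i\to C$, then in suitable fixed coordinates the Weierstrass polynomials of $C_i$ converge to that of $C$; see \cite{Chirka}. So local equations can be chosen to depend continuously on the curve. A {\bf filling} of $C$ is a function $s:U_\R\to\{\pm1\}$ that is locally equal, almost everywhere, to the sign of a local equation. Fillings carry the $L^1_{\mathrm{loc}}$ topology.

\begin{definition}\label{def:cap}
A {\bf holomorphic $p$-sweepout} of $(U,J)$ consists of a compact metrizable space $K$, a double cover $\widetilde K\to K$ whose class $\lambda$ satisfies $\lambda^p\ne0$, and a continuous family $(C_x,s_x)$, $x\in\widetilde K$, of real curves with fillings such that
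\[
(C_{-x},s_{-x})=(C_x,-s_x).
\]
Here $x\mapsto-x$ is the deck involution. Let $c_p(U,J)$ be the infimum of $\sup_x\cA(C_x)$ over all holomorphic $p$-sweepouts. We define
\[
c_p(X)=\sup_{(U,J)}c_p(U,J)\in[0,\infty],
\]
where $U\Subset X$ is open and invariant, and $J$ is admissible on a neighborhood of $\overline U$. We put $c_0=0$.
\end{definition}

A real symplectic embedding $X\to X'$ of four-manifolds carries each pair $(U,J)$ to a pair in $X'$. Hence $c_p(X)\le c_p(X')$. We also have the usual Lusternik--Schnirelmann inequality.

\begin{lemma}\label{lem:union}
If $p=p_1+\dots+p_k$, then $c_p(X_1\sqcup\dots\sqcup X_k)\ge\sum_ic_{p_i}(X_i)$.
\end{lemma}

\begin{proof}
We may assume that all $p_i\ge1$. Fix pairs $(U_i,J_i)$, numbers $a_i<c_{p_i}(U_i,J_i)$, and a holomorphic $p$-sweepout of the union. The class $\lambda^{p_i}$ vanishes on the compact set $K_i=\{x:\cA(C_x\cap U_i)\le a_i\}$, hence on a neighborhood of it. As $\lambda^p\neq0$, the sets $K_i$ do not cover $K$. So some curve has area greater than $\sum a_i$.
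\end{proof}

\subsection{Passing to the real locus}

\begin{lemma}\label{lem:equation}
For a holomorphic sweepout there is a continuous odd map $\widetilde K\to C^\infty(U_\R)$, $x\mapsto f_x$, such that $f_x$ is locally a positive smooth multiple of a local equation of $C_x$ with sign $s_x$.
\end{lemma}

\begin{proof}
Near each point of $\widetilde K\times U_\R$ choose local equations that are continuous in $x$. The sign that relates them to $s_x$ is locally constant in $x$, since $s_x$ is $L^1_{\mathrm{loc}}$-continuous. So we may assume that they have sign $s_x$. Their ratios are then positive smooth functions. Patch them with a partition of unity that is smooth in the second variable, and replace the result $f_x$ by $f_x-f_{-x}$.
\end{proof}

A zero of a function $f$ is called singular if $df$ vanishes there. Each $f_x$ vanishes to finite order, and its singular zeros are isolated.

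\begin{lemma}\label{lem:nodal}
Let $f$ be a smooth function on a Riemannian surface that vanishes to finite order and has isolated singular zeros. Let $B$ be a compact set. For all $f'$ in some $C^\infty$ neighborhood of $f$, all $q\in B$ and all small $r$, we have $\cH^1(\{f'=0\}\cap B_r(q))\le Cr$ with a uniform constant $C$. Moreover,
\[
\limsup_{f'\to f}\cH^1(\{f'=0\}\cap B)\le\cH^1(\{f=0\}\cap B).
\]
\end{lemma}

\begin{proof}
Near a zero of order $k$, choose coordinates in which $\partial_1^kf$ and $\partial_2^kf$ are both nonzero. The same then holds for $f'$. The set $\{f'=0\}$ is rectifiable, being covered by the regular zero sets of derivatives of $f'$. By Rolle's theorem it meets each coordinate line at most $k$ times. This gives the first bound. The second follows by using the first near the singular zeros of $f$, and the implicit function theorem elsewhere.
\end{proof}

\begin{lemma}\label{lem:realpart}
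Let $\{C_x\}$ be a holomorphic $p$-sweepout of $U$, and let $M'\subset U_\R$ be a compact connected smooth domain with a metric $g'$. Then $\omega_p(M',g')\le\sup_x\cH^1_{g'}(C_x\cap M')$.
\end{lemma}

\begin{proof}
Let $L$ exceed the supremum. By Lemma \ref{lem:nodal}, the compact set $\{f_x\}$ is covered by finitely many convex open sets of functions whose zero sets have length less than $L$ in $M'$ and satisfy a uniform bound $Cr$ in balls. Take a fine finite open cover of $K$ and lift it to $\widetilde K$. The nerves form a double cover $\widetilde Y\to Y$. Its class pulls back to $\lambda$ under the canonical map $K\to Y$, so its $p$-th power is nonzero. Send each vertex of $\widetilde Y$ equivariantly to $f_x$, for a point $x$ in the corresponding open set, and extend linearly. If the cover is fine, each simplex lands in one of the convex sets. The sets $\{f>0\}\cap M'$ then form a $p$-sweepout of mass less than $L$.
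\end{proof}

\section{The lower bound in the main theorem}\label{S:lower}

We write $d^cf=-df\circ J$, so that $dd^cf=\Delta f\,dx\wedge dy$ on $\C$. Let $(\Sigma,g)$ be a closed real-analytic surface. On $T^*\Sigma$ let $\pi$ be the projection, and put
\[
u=|\xi|_g,\qquad N_r=\{u<r\},\qquad\delta_r(q,\xi)=(q,r\xi).
\]
Thus $\delta_r^*\Omega=r\Omega$. By \cite{GS,LS}, some tube $N_{r_1}$ has an integrable admissible structure $J_g$ such that $u$ is plurisubharmonic,
\[
\Omega=dd^c(u^2/2),
\]
and the K\"ahler metric restricts to $g$ on $\Sigma$. Near $\Sigma$, this tube is equivariantly biholomorphic to any other complexification of $\Sigma$.

\begin{lemma}\label{lem:tube}
The area in the tube has the following properties.
\begin{enumerate}[label=(\roman*)]
\item Let $J$ be tame on $N_{r_1}$ and equal to $J_g$ outside $N_\tau$. For each $J$-holomorphic cycle $C$ in $N_{r_1}$, the ratio $\cA(C\cap N_r)/r$ is nondecreasing for $r\in[\tau,r_1)$.
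\item For a real $J_g$-curve $C$ in $N_{r_1}$, this ratio tends to $2\cH^1(C\cap\Sigma)$ as $r\to0$.
\item Let $B\subset\Sigma$ be a compact subset of an open set $G\subset\Sigma$. There is a constant $C_0$ such that, for $r<r_1/2$, every real $J_g$-curve $C$ in $N_r\cap\pi^{-1}(G)$ satisfies
\[
2r\,\cH^1(C\cap B)\le(1+C_0r^2)\,\cA(C).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
All $d^c$ are taken with respect to $J_g$. The form $u\,d^cu$ is a smooth primitive of $\Omega$ on the whole tube. By Stokes' theorem, $\cA(C\cap N_r)/r=\int_{C\cap\partial N_r}d^cu$ for almost every $r$. The increment of this integral between two radii larger than $\tau$ is the integral of $dd^cu$ over a $J_g$-holomorphic piece of $C$. It is nonnegative, and (i) follows.

Now let $C$ be a real $J_g$-curve. The function $u$ is Lipschitz and subharmonic on the normalization of $C$, so $\nu=dd^cu|_C$ is a positive measure without atoms. Outside a discrete set, $C\cap\Sigma$ consists of analytic arcs $\gamma(x)$, near which $C$ is parametrized by $\gamma(x+iy)$. There $u=|y|\,a(x,y)$, with $a$ smooth and $a(x,0)=|\gamma'(x)|_g$. Hence the restriction of $\nu$ to $\Sigma$ is twice the length measure of $C\cap\Sigma$.

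The function $\varphi=\frac12(r-u)_+^2$ is $C^{1,1}$ away from $\Sigma$. On $C$ it satisfies $dd^c\varphi=\Omega-r\nu$ in $N_r$, and $dd^c\varphi=0$ elsewhere. For $\chi\in C^\infty(\Sigma)$, pulled back by $\pi$, integration by parts gives
\begin{equation}\label{eq:green}
\int_{C\cap N_r}\chi\,\Omega-r\int_{N_r}\chi\,d\nu=\int_C\varphi\,dd^c\chi .
\end{equation}
Taking $\chi=1$ proves (ii). For (iii), take $0\le\chi\le1$ with support in $G$ and equal to $1$ on $B$. Apply \eqref{eq:green} with radii increasing to $r$. Its right side is at most $C_0r^2\cA(C)$ in absolute value.
\end{proof}

\begin{proof}[Proof of $\ge$ in Theorem \ref{thm:main}]
Place $M$ in a closed analytic surface $\Sigma$. Given $\eps>0$, choose an analytic metric $g'$ on $\Sigma$ with $(1-\eps)^2g<g'<g$ on $M$. Choose a compact domain $M'$ that is $(1+\eps)$-bi-Lipschitz to $M$, and an open set $G$, with $M'\subset G\Subset\operatorname{int}M$. Then $U=\{|\xi|_{g'}<1\}\cap\pi^{-1}(G)$ is relatively compact in $D^*M$. For small $r$, the structure $J=\delta_r^*J_{g'}$ is admissible near $\overline U$. By Lemma \ref{lem:tube}(iii), every real $J$-curve in $U$ satisfies $2\cH^1_{g'}(C\cap M')\le(1+C_0r^2)\cA(C)$. Lemma \ref{lem:realpart} gives
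\[
2\,\omega_p(M',g')\le(1+C_0r^2)\,c_p(D^*M).
\]
Let $r\to0$, and then $\eps\to0$.
\end{proof}

\section{Construction of algebraic sweepouts}\label{S:alg}

Every closed connected surface $\Sigma$ is diffeomorphic to the real locus of a smooth simply connected real projective surface $Z$. If $\Sigma$ is not orientable, blow up $\mathbb{CP}^2$ at real points. If it is orientable, write it as a regular zero set in $\R^3$ of a function that is positive outside. Approximate this function by a polynomial on a large ball, and add a high power of $|x|^2/R^2$, where $B_R$ is a smaller ball containing $\Sigma$. After a small real perturbation, this defines a smooth surface in $\mathbb{CP}^3$ with the required real locus.

Fix such a $Z\subset\mathbb{CP}^l$, let $\sigma$ be conjugation, and identify $\Sigma$ with $Z_\R$. Let $Q=\sum z_j^2$, and let $V_d$ be the space of real sections of $\cO_Z(2d)$. Dividing by $Q^d$, we view them as functions on $\Sigma$. The union $\cR$ of the increasing spaces $V_d$ is an algebra. It contains the components $z_jz_k/Q$ of an embedding of $\Sigma$ in a Euclidean space, so it is dense in $C^\infty(\Sigma)$. The points of $\PP(V_d)$ are real divisors in $Z$. On the reduced ones, the double cover by fillings is the tautological double cover, whose class we again call $\lambda$.

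\begin{proposition}\label{prop:alg}
Let $g$ be a metric on $\Sigma$ and let $L>\omega_p(\Sigma,g)$. For all large $d$ there are a finite complex $Y$ and a map $Y\to\PP(V_d)$, with $\lambda^p\ne0$ on $Y$, whose values are reduced curves $C$ with $\cH^1(C\cap\Sigma)<L$.
\end{proposition}

This is a version of Talipov's filtration formula \cite[Theorem 1.4 and Remark 1.5]{Talipov}. We need the curves to be reduced, so we include a proof. The weights used below appear in Talipov's argument, and are also those of Viro's patchworking.

\begin{proof}
By the interpolation theorems of \cite[Section 3]{MN17} and \cite[Section 2]{LMN}, the widths can be computed with sweepouts that are continuous in mass. Let $E_x$, $x\in\widetilde Y$, be such a $p$-sweepout, lifted to the double cover, with mass at most $L_0<L$. The perimeter measures $\mu_x$ are continuous in total variation. Put $m=\dim Y+1$ and fix $\eps>0$.

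\smallskip
\noindent{\bf Step 1: the vertices.}
Choose a positive Morse function $h\in\cR$ whose level sets are null for every $\mu_x$. A generic linear function of the ambient Euclidean space, plus a constant, will do. Indeed, it suffices to treat a countable dense set of $x$, and by Fubini's theorem $dh$ is then nonzero on $\mu_x$-almost every tangent line. By compactness there is $\rho\in(0,1)$ with $\mu_x(\{|h-c|\le\rho\})<\eps$ for all $x$ and $c$.

Every open set $G$ with piecewise smooth boundary satisfies
\begin{equation}\label{eq:trace}
\cH^1(G\cap\{h=c\})\le\eps+\cH^1(\partial G\cap\{|h-c|\le\rho\})+C_\eps|G|/\rho .
\end{equation}
To see this, take a cutoff $0\le\zeta\le1$ that vanishes near the critical points of $h$, such that $\{\zeta<1\}$ meets each level set in length less than $\eps$. Then apply the divergence theorem on $G\cap\{h>c\}$ to the field $\zeta\,(1-(h-c)/\rho)_+\nabla h/|\nabla h|$.

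Triangulate $Y$ so finely that $\|\mu_v-\mu_w\|<\eps$ and $C_\eps|E_v\triangle E_w|<\eps\rho$ for adjacent vertices $v,w$ of $\widetilde Y$. Approximate each $E_v$, in $L^1$ and in perimeter, by a set $\{f_v>0\}$, where $f_v=-f_{-v}\in\cR$ has $0$ as a regular value. Since $h_*\mu_v$ has no atoms, we can arrange that
\begin{equation}\label{eq:interval}
\bigl|\cH^1(\{f_v=0\}\cap h^{-1}(I))-\mu_v(h^{-1}(I))\bigr|<\eps
\end{equation}
for all intervals $I$. By \eqref{eq:trace} we then have, for adjacent $v,w$ and all $c$,
\begin{equation}\label{eq:disagree}
\cH^1(\{f_vf_w<0\}\cap\{h=c\})\le6\eps .
\end{equation}

Label the vertices of $Y$ by distinct positive integers $n(v)$, and let $b_v(x)$ be the barycentric coordinates on $\widetilde Y$. For integers $k\ge1$, consider the odd family
\[
F_{x,k}=\sum_vb_v(x)\,h^{k\,n(v)}f_v\in\cR .
\]
We take the $f_v$ generic in some $V_{d_0}$ with $d_0$ large. Then no $f_v$ vanishes on an arc of a level set of $h$. Also, each $F_{x,k}$ has fewer than $m$ singular zeros, by Sard's theorem. Indeed, $m$ singular zeros impose $3m$ independent conditions on the $f_v$, while these points and $x$ depend on at most $3m-1$ parameters.

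\smallskip
\noindent{\bf Step 2: the length.}
We claim that
\begin{equation}\label{eq:patch}
\limsup_{k\to\infty}\ \sup_x\cH^1(\{F_{x,k}=0\})\le L_0+(2m+3m^4)\eps .
\end{equation}
With $b_v$ and $k$ as real parameters, these zero sets form a definable family in the o-minimal structure $\R_{\exp}$ \cite{Wilkie}. So their hyperplane sections have a bounded number of components. By Crofton's formula their length in a ball of radius $r$ is at most $Cr$, with $C$ independent of $x$ and $k$.

Take $k_i\to\infty$ and points $x_i$ in a fixed open simplex. From now on $v$ runs over its vertices. Write $F_i=F_{x_i,k_i}$ and $t=\log h$. After passing to a subsequence, the length measures of $\{F_i=0\}$ converge to a measure $\theta$ without atoms, and $k_i^{-1}\log b_v(x_i)\to e_v\in[-\infty,0]$, where $\max e_v=0$. The lines $e_v+n(v)t$ have distinct slopes. Hence at most $m-1$ break points divide the $t$-axis into open intervals, on each of which one line lies strictly above the others. If this is the line of $v$, then over that interval
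\[
F_i/\bigl(b_v(x_i)h^{k_in(v)}\bigr)\to f_v\quad\text{in }C^1_{\mathrm{loc}},
\]
and $\theta$ is the length measure of $\{f_v=0\}$. By \eqref{eq:interval}, these intervals contribute at most $L_0+2m\eps$ to the mass of $\theta$.

Consider a level set of $t$ at a break point. We may ignore the finitely many points on it where $dh$ or some $f_v$ vanishes. Near a point where all $f_v$ have the same sign, $\theta=0$. Near any other point use coordinates $(y,t)$, with $y$ the arclength along the level set. On a segment $y=\mathrm{const}$ we have $F_i=\sum a_v(t)e^{k_in(v)t}$, where the $a_v$ do not vanish and the derivatives of $\log|a_v|$ are bounded independently of $i$. For large $i$, dividing by one term and differentiating gives a sum of the same kind with one term fewer. By Rolle's theorem, $F_i$ has at most $m-1$ zeros on the segment. On a segment $t=\mathrm{const}$, the function $F_i$ agrees with a linear combination of the $f_v$, so it has a bounded number of zeros for almost every $t$. Integrating both counts over a thin strip, and letting its width tend to zero, gives $\theta\le(m-1)\cH^1$ on the level set near this point. By \eqref{eq:disagree}, the break points contribute at most $(m-1)^2\binom m2\,6\eps\le3m^4\eps$. This proves \eqref{eq:patch}.

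\smallskip
\noindent{\bf Step 3: reducedness.}
Choose $\eps$ and then $k$ so that all $F_{x,k}$ have nodal length less than $L$. For large $d$ they define a map $Y\to\PP(V_d)$ that pulls the tautological cover back to $\widetilde Y$. By Lemma \ref{lem:nodal}, the length bound survives a small perturbation of this map. A nonreduced real divisor has $m$ distinct conjugate pairs of singular points. For large $d$, each pair imposes six independent real conditions and depends on four parameters. So the nonreduced divisors form a semialgebraic set of codimension at least $2m>\dim Y$, and a small perturbation avoids them.
\end{proof}

\section{The upper bound in the main theorem}\label{S:upper}

Let $L>\omega_p(M,g)$. We must show that $c_p(D^*M)\le2L$.

We first reduce to a closed analytic surface. If $M$ has boundary, let $\Sigma$ be its double, and double a mass-continuous $p$-sweepout of mass less than $L$. The doubled sets have no perimeter on $\partial M$, and by compactness their perimeter in a thin collar of $\partial M$ is uniformly small. Extend $g$ to $\Sigma$, and multiply it by a function that equals $1$ on $M$ and becomes very small just outside $M$. We obtain a metric with $\omega_p(\Sigma)<L$. If $M$ is closed, let $\Sigma=M$. In both cases, write $\Sigma=Z_\R$ and replace the metric by a slightly larger analytic one. Then $D^*M\subset D^*\Sigma$.

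It therefore suffices to prove that $c_p(U,J)\le2L$ when $g$ is analytic on $\Sigma=Z_\R$, $\omega_p(\Sigma,g)<L$, $U\Subset N_1$, and $J$ is admissible near $\overline U$. We fix these data.

\subsection{The ambient surface}

Let $J_0$ be the complex structure of $Z$, and identify a neighborhood of $\Sigma$ with $(N_{r_1},J_g)$. The function $\varrho=\log(\sum|z_j|^2/|Q|)$ is a potential for a multiple of the Fubini--Study form. It is nonnegative and vanishes exactly on $\Sigma$. For large $R$, a regularized maximum of $u^2/2$ and $R\varrho-1$ equals the first function near $\Sigma$ and the second outside a smaller tube. It defines a K\"ahler form on $Z$ with $\sigma^*\Omega=-\Omega$, which equals the canonical form on some tube $N_{2r_0}$. We call it $\Omega$ as well.

Let $A\in H_2(Z;\Z)$ be the class of the divisors in $\PP=\PP(V_d)$, let $K_Z$ be the canonical class, and let $p_g=h^{2,0}(Z)$. We take $d$ so large that Proposition \ref{prop:alg} applies, $A\cdot A>K_Z\cdot A$, and $\cO_Z(2d)$ has no higher cohomology and separates $1$-jets at pairs of points. As $Z$ is simply connected, $\PP$ is the set of all invariant effective divisors of class $A$. By Riemann--Roch,
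\begin{equation}\label{eq:dim}
n:=\dim\PP=p_g+\tfrac12(A\cdot A-K_Z\cdot A).
\end{equation}

For $0<s<r_0$, let
\[
\cU_s=\{C\in\PP:\ C\text{ is reduced and }\cA(C\cap\overline{N_s})<2Ls\}.
\]
These sets are open. By Lemma \ref{lem:tube}(i) and (ii), they grow as $s$ decreases, and their union contains the family of Proposition \ref{prop:alg}. So we can fix $s$ and an open set $\cU\Subset\cU_s$ with
\begin{equation}\label{eq:U}
\lambda^p\ne0\quad\text{in }H^p(\cU).
\end{equation}

\subsection{A family of almost complex structures}

The Cayley transform with respect to $J_0$ identifies the tame structures at a point with a convex set of $J_0$-antilinear maps. We use these coordinates to patch and to perturb almost complex structures.

\begin{lemma}\label{lem:path}
For each $\tau\in(0,s)$ there is a smooth path $J_t$, $t\in[0,1]$, of admissible structures on $Z$, starting at $J_0$, such that
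\begin{enumerate}[label=(\roman*)]
\item $J_t=J_0$ outside $N_\tau$;
\item $J_1=(\delta_\tau)_*J$ on $\delta_\tau U$;
\item near the closure of a thinner tube $N'$, we have $J_t=\psi_t^*J_0$ for a smooth family of equivariant embeddings $\psi_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $J'=(\delta_\tau)_*J$. Along $\Sigma$, a structure that anticommutes with $d\sigma$ is determined by its block $S:T\Sigma\to T^*\Sigma$. It is tame exactly when $S$, or equivalently $S^{-1}$, has positive definite symmetric part. Let $S_0$ and $S'$ be the blocks of $J_0$ and $J'$.

Since $J'$ is integrable near the real locus, it gives an analytic structure to a neighborhood $G$ of $\overline U\cap\Sigma$ in $\Sigma$. Let $\chi\in C_c^\infty(G)$, $0\le\chi\le1$, equal $1$ near $\overline U\cap\Sigma$. By \cite{Grauert}, the inclusion $G\to\Sigma$ can be approximated in $C^1$, near the support of $\chi$, by maps $b$ that are analytic from this structure to the given one. The complexification $\psi$ of $b$ is equivariant and $(J',J_0)$-holomorphic. For $z$ near $\Sigma$, let $\psi_t(z)$ be the point at time $t\chi(\pi z)$ on the short geodesic from $z$ to $\psi(z)$.

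Along $\Sigma$, up to an error that tends to zero as $b$ approaches the inclusion,
\[
d\psi_t=\operatorname{diag}\bigl(1,\ (1-t\chi)+t\chi\,S_0S'^{-1}\bigr).
\]
So the inverse of the block of $\psi_t^*J_0$ is close to $(1-t\chi)S_0^{-1}+t\chi S'^{-1}$. Hence, on a thin tube, $\psi_t$ is an embedding and $\psi_t^*J_0$ is tame. On a thin enough tube we also have $\psi_1^*J_0=J'$ near $\delta_\tau\overline U$. An invariant partition of unity in Cayley coordinates extends these structures to $Z$.
\end{proof}

If $p_g>0$, the curves in $\PP$ are obstructed and need not survive a change of $J$. We add $p_g$ parameters to compensate, following an idea of Lee \cite{Lee}. Let $H$ be the space of real parts $\beta$ of holomorphic $2$-forms such that $\sigma^*\beta=-\beta$. It has dimension $p_g$, and we fix a norm $\|\cdot\|$ on it. Its elements are self-dual, are orthogonal to $\Omega$ at each point, and vanish on $A$. Let $\kappa\ge0$ be a smooth invariant function that is positive exactly on $O=Z\setminus\overline{N_{r_0}}$. Let $I_\beta$ be the orthogonal almost complex structure whose fundamental form is a positive multiple of $\Omega+\kappa\beta$. It is admissible, and it equals $J_0$ wherever $\kappa\beta=0$.

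The self-dual part of an $I_\beta$-complex line is proportional to $\Omega+\kappa\beta$. Normalize the inner product on $2$-forms so that $|\Omega|=1$. Then every self-dual form $\alpha$ orthogonal to $\Omega$ satisfies
\begin{equation}\label{eq:period}
\alpha=\kappa\,\langle\beta,\alpha\rangle\,\Omega\qquad\text{on each $I_\beta$-complex line.}
\end{equation}

For $t\in[0,1]$ and $\|\beta\|\le1$, we define $J_{t,\beta}$ to be $J_t$ on $\overline{N_{r_0}}$ and $I_\beta+t\,\Xi$ on $O$, the sum being taken in Cayley coordinates. Here $\Xi$ is a smooth perturbation that respects $\sigma$, vanishes on $\overline{N_{r_0}}$, and has $C^0$ norm less than $\tau$. It will be chosen generically. Since $\Omega$ is exact on $N_{2r_0}$, every component of a closed $J_{t,\beta}$-holomorphic cycle meets $O$.

\subsection{The curves stay close to algebraic curves}

A holomorphic cycle $C$ of class $A$ defines the positive measure $\Omega|_C$ on $Z$. This embeds $\PP$ in the compact metrizable space of measures of mass $\Omega(A)$. Since $\PP$ is a manifold, there is a retraction $\Psi$ of a neighborhood of $\PP$ onto $\PP$. We write $\Psi(C)$ for $\Psi(\Omega|_C)$.

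\begin{proposition}\label{prop:close}
The following holds for all small $\tau$, whatever the choices of $J_t$ and $\Xi$. For every invariant $J_{t,\beta}$-holomorphic cycle $C$ of class $A$, the divisor $\Psi(C)$ is defined. If $\Psi(C)\in\overline\cU$, then $C$ is reduced, $\|\beta\|<1$, and
\begin{equation}\label{eq:small}
\cA(C\cap N_\tau)<2L\tau .
\end{equation}
\end{proposition}

\begin{proof}
Consider any sequence $\tau_i\to0$, with corresponding structures, parameters $\beta_i\to\beta$, and cycles $C_i$. It suffices to prove the conclusions along a subsequence.

On compact subsets of $Z\setminus\Sigma$ the structures converge uniformly to $I_\beta$, and the masses of the $C_i$ are bounded. By the Federer--Fleming theorem, a subsequence converges there to a locally integral cycle $T$ of finite mass, with $\sigma_\#T=-T$. The fundamental form of $I_\beta$ has comass one, and on these compact sets it restricts to $1-o(1)$ times the area form of $C_i$. By lower semicontinuity of mass, the tangent planes of $T$ are positively oriented $I_\beta$-complex lines. We extend $T$ by zero across $\Sigma$. Lemma \ref{lem:tube}(i) gives $\cA(C_i\cap N_r)\le r\,\Omega(A)/r_0$ for $\tau_i\le r\le r_0$. Hence
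\begin{equation}\label{eq:measures}
\Omega|_{C_i}\to\Omega|_T\qquad\text{as measures on all of }Z.
\end{equation}

We claim that $T$ is closed in $Z$. This is the reflection principle for analytic curves; compare \cite{Shiffman,Alexander}. Since $T$ vanishes on invariant forms, it suffices to show that $T(d\eta)=0$ for $1$-forms with $\sigma^*\eta=-\eta$. Such a form vanishes on $T\Sigma$. After subtracting an exact form, we may assume that $|\eta|=O(u)$ near $\Sigma$. Let $\zeta_r$ be a cutoff supported in $N_r$, equal to $1$ near $\Sigma$, with $|d\zeta_r|=O(1/r)$. Then $T(d\eta)=T(d(\zeta_r\eta))=O(\|T\|(N_r))$, which tends to zero with $r$.

Next, $T$ has class $A$. Indeed, $T$ and $C_i$ both vanish on invariant closed forms. An anti-invariant closed $2$-form restricts to zero on $\Sigma$, so it is cohomologous to a form that vanishes near $\Sigma$. On such a form, $C_i$ converges to $T$.

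Now \eqref{eq:period} gives $0=T(\beta)=\int_T\kappa|\beta|^2\,\Omega$. So $\kappa\beta=0$ on the support of $T$, and the tangent planes of $T$ are $J_0$-complex. By King's theorem \cite{King}, a closed positive rectifiable current of type $(1,1)$ is an effective divisor. Thus $T\in\PP$. By \eqref{eq:measures}, $\Psi(C_i)$ is defined for large $i$ and converges to $T$.

Suppose that $\Psi(C_i)\in\overline\cU$. Then $T\in\cU_s$, so $T$ is reduced. Each of its components meets $O$. If $\beta\ne0$, they all lie in the zero divisor of a holomorphic $2$-form, which contradicts $A\cdot A>K_Z\cdot A$. So $\beta_i\to0$.

Suppose that $C_i$ has a multiple component $D_i$ for infinitely many $i$. As $D_i$ meets $O$, its area outside $N_{r_0/2}$ is bounded below, by the monotonicity lemma for holomorphic curves. A subsequence converges on $Z\setminus\Sigma$ to a nonzero integral current $D$, and both $D$ and $T-2D$ are positive. This is impossible, because $T$ is reduced.

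Finally, \eqref{eq:measures} gives $\cA(C_i\cap\overline{N_s})<2Ls$ for large $i$. Lemma \ref{lem:tube}(i) turns this into \eqref{eq:small}.
\end{proof}

\subsection{The moduli space}

Fix $\tau$ as in Proposition \ref{prop:close}, and a path $J_t$. Let $\cW$ be the space of triples $(t,\beta,C)$, where $\|\beta\|<1$ and $C$ is a real $J_{t,\beta}$-curve in $Z$ of class $A$ with $\Psi(C)\in\cU$. Let $\cW_t$ be the slice at time $t$. The adjunction formula bounds the genus of these curves. By Gromov compactness and Proposition \ref{prop:close}, the map
\[
\Psi:\cW\to\cU
\]
is proper. At $t=0$, the argument with \eqref{eq:period} in the last proof shows that $C$ is algebraic and $\beta=0$. Therefore $\cW_0=\cU$, and $\Psi$ is the identity on it.

Let $\cS\subset\cW$ be the set where $C$ has a singular point outside $N'$.

\begin{proposition}\label{prop:moduli}
For generic $\Xi$, the set $\cS$ is closed, and $\cW\setminus\cS$ is an $(n+1)$-manifold with boundary $(\cW_0\cup\cW_1)\setminus\cS$. The covering dimension of $\cS$ is at most $n-1$, and that of $\cS\cap(\cW_0\cup\cW_1)$ is at most $n-2$.
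\end{proposition}

\begin{proof}
{\bf Step 1: charts.}
Let $(t_0,\beta_0,C_0)\in\cW\setminus\cS$. The structure is integrable near the singular points of $C_0$, so no gluing analysis is needed; this device is also used in \cite{ST}. By Lemma \ref{lem:path}(iii), after applying a family of equivariant diffeomorphisms, we may assume that the structure near these points is independent of $t$, for $t$ near $t_0$.

Choose an invariant collection of small bidisks in $N'$, with coordinates $(z,w)$, centered at the singular points. In each of them $C_0$ is the zero set of a Weierstrass polynomial $P_0$ in $w$, with simple roots for $z\ne0$. Let $C_0'$ be the part of $C_0$ outside the open bidisks. It is a smooth compact surface with boundary. Choose an equivariant tubular neighborhood of it, whose fibers are the $w$-disks near $\partial C_0'$.

By Allard's theorem \cite{Allard}, a curve that is close to $C_0$ as a current is the graph of a small normal section $v$ over $C_0'$. In each bidisk it is the zero set of a monic polynomial $P$ in $w$ close to $P_0$. We take $v$ of class $C^{1,1/2}$, and the coefficients of $P$ holomorphic in $z$ and $C^{1,1/2}$ up to the boundary. The pair $(v,P)$ satisfies two equations: the graph of $v$ is $J_{t,\beta}$-holomorphic, and $P$ vanishes on its boundary. Conversely, a solution near $(0,P_0)$ gives a holomorphic curve, since the pieces join holomorphically by Morera's theorem. By elliptic regularity, $\cW$ is thus locally homeomorphic to the set of invariant zeros of a smooth map between Banach spaces. The singular points of these curves lie in the bidisks, so $\cW\setminus\cS$ is open.

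The linearization in $(v,P)$ is
\[
\mathbf D(v,\dot P)=\bigl(Dv,\ (\partial_wP_0\cdot v+\dot P)|_{\partial C_0'}\bigr),
\]
where $D$ is the normal Cauchy--Riemann operator. It differs from its complex linear part by a term of order zero. View $C_0$ as a reduced complex curve. Let $\cN$ be the holomorphic line bundle on it that is the normal bundle over $C_0'$ and is $\cO(C_0)|_{C_0}$ in the bidisks. By Weierstrass division, its sections in a bidisk are exactly the quotients $\dot P/P_0$ with $\deg_w\dot P<\deg_wP_0$. So the complex linear part of $\mathbf D$ is the Mayer--Vietoris operator, with kernel $H^0(C_0,\cN)$ and cokernel $H^1(C_0,\cN)$. The degree of $\cN$ is $A\cdot A$, and the arithmetic genus satisfies $2p_a-2=A\cdot A+K_Z\cdot A$. Hence the complex index is $\frac12(A\cdot A-K_Z\cdot A)$. This is also the real index of $\mathbf D$ on invariant pairs. With the parameter $\beta$ included, the index is $n$, by \eqref{eq:dim}.

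\smallskip
\noindent{\bf Step 2: regularity at $t=0$.}
Here $C_0$ is algebraic and $\mathbf D$ is complex linear. The sequence $0\to\cO_Z\to\cO_Z(C_0)\to\cN\to0$ gives $H^1(\cN)\cong H^2(\cO_Z)$. So the invariant part of the cokernel has dimension $p_g$. The derivative of the equation in the direction $\beta\in H$ is an $\cN$-valued $(0,1)$-form $e_\beta$, supported away from the bidisks. Let $\alpha$ be the holomorphic $2$-form with real part $\beta$. Linearizing \eqref{eq:period} shows that, up to a nonzero constant, the contraction of $e_\beta$ with $\alpha$ is $\kappa\langle\beta,\alpha\rangle\Omega$. Its integral over $C_0$ is the Serre pairing of $[e_\beta]\in H^1(\cN)$ with $\alpha|_{C_0}$. For $\beta\neq0$ it has real part $\int_{C_0}\kappa|\beta|^2\Omega>0$, since $C_0$ is not contained in a canonical divisor. So $\beta\mapsto[e_\beta]$ is injective, and hence onto the invariant cokernel. Thus the equation is regular at $t=0$.

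\smallskip
\noindent{\bf Step 3: regularity for $t>0$.}
A nonzero element of the cokernel gives a nonzero solution of the adjoint equation on $C_0'$. By unique continuation its zeros are isolated on some component. This component meets $O$, where $\sigma$ acts freely. So there is a small disk in $C_0'\cap O$, disjoint from its conjugate, on which the solution does not vanish. An invariant variation of $\Xi$ near these two disks pairs nontrivially with it. The equation is therefore regular when $\Xi$ is allowed to vary. By the Sard--Smale argument \cite[Chapter 3]{MS}, it is regular for generic $\Xi$, both over $0<t<1$ and at $t=1$. This proves the statement about $\cW\setminus\cS$.

\smallskip
\noindent{\bf Step 4: the singular set.}
A curve in $\cS$ has a nonreal singular point, and hence at least two singular points. Its normalization is a simple equivariant map from a closed surface $\widehat C$. The adjunction formula \cite[Appendix E]{MS} gives
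\[
-\chi(\widehat C)=A\cdot A+K_Z\cdot A-2\delta,\qquad\delta\ge2 .
\]
The moduli space of unparametrized simple real curves of a given topological type has index
\[
-K_Z\cdot A-\tfrac12\chi(\widehat C)=\tfrac12(A\cdot A-K_Z\cdot A)-\delta ,
\]
which is half the real index of the problem without symmetry; compare \cite{Welschinger}. Every component has injective points in $O$. As in Step 3, these spaces are regular for generic $\Xi$ when $t>0$. With the parameters included, they are manifolds of dimension at most $n-1$ over $0<t<1$, and at most $n-2$ at $t=1$. They map continuously and injectively to the space of triples $(t,\beta,C)$. At $t=0$, the set $\cS\cap\cW_0$ lies in a semialgebraic set of codimension at least two in $\PP$, by the count in Step 3 of Proposition \ref{prop:alg}. All these sets are $\sigma$-compact, so the countable sum theorem for dimension finishes the proof.
\end{proof}

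\subsection{The upper bound}

\begin{proof}[Proof of $\le$ in Theorem \ref{thm:main}]
The local equations define a real line bundle on $\cW\times\Sigma$, and a filling of a curve is an orientation of this bundle over $\Sigma$. So the curves that have a filling form an open and closed subset of $\cW$. It contains $\cW_0$. We replace $\cW$ by this subset. Since $\Sigma$ is connected, the fillings now form a double cover of $\cW$. Its class $\lambda\in H^1(\cW)$ restricts to the class in \eqref{eq:U} on $\cW_0=\cU$.

Put $B=\cW_0\sqcup\cW_1$ and $I=\cW\setminus B$. By the dimension bounds in Proposition \ref{prop:moduli}, the maps
\[
H^n_c(B\setminus\cS)\to H^n_c(B),\qquad H^{n+1}_c(I\setminus\cS)\to H_c^{n+1}(I)
\]
are isomorphisms. The first lets us integrate classes in $H^n_c(B)$, with values in $\Z_2$. Both commute with the coboundary map. A class restricted from $H^n_c(\cW)$ has zero coboundary. Hence so does the corresponding class on the boundary of the manifold $\cW\setminus\cS$, and its integral vanishes. Therefore
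\begin{equation}\label{eq:cobordism}
\int_{\cW_0}a=\int_{\cW_1}a\qquad\text{for all }a\in H_c^n(\cW).
\end{equation}

By \eqref{eq:U} and Poincar\'e duality, there is $\eta\in H_c^{n-p}(\cU)$ with $\int_\cU\lambda^p\eta=1$. It is supported in a compact set $K_0\subset\cU$. As $\Psi$ is proper, we can apply \eqref{eq:cobordism} to $a=\lambda^p\,\Psi^*\eta$. We find that $a\neq0$ on $\cW_1$. Hence $\lambda^p\ne0$ on the compact set
\[
K=\cW_1\cap\Psi^{-1}(K_0).
\]

Restrict the curves in $K$, and their fillings, to $\delta_\tau U\subset N_\tau$, and pull them back by $\delta_\tau$. By Lemma \ref{lem:path}(ii), this is a holomorphic $p$-sweepout of $(U,J)$. By \eqref{eq:small}, each of its curves has area less than $2L$. Thus $c_p(U,J)\le2L$. This completes the proofs of Theorems \ref{thm:main} and \ref{thm:monotone}.
\end{proof}

\section{Applications}\label{S:app}

\subsection{Contact isotopies}

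\begin{proof}[Proof of Corollary \ref{cor:contact}]
The isotopy lifts to a homogeneous Hamiltonian isotopy $\widehat\psi_t$ of $T^*M\setminus0$ that commutes with $\sigma$. Its Hamiltonian is odd under $\sigma$, and $|\widehat\psi_1(\xi)|_{g_2}=|\xi|_{g_1}/f$. Multiply the Hamiltonian by an invariant function that vanishes near the zero section and equals $1$ on all trajectories starting in $\{|\xi|_{g_1}\ge1\}$. The new time-one map is a real symplectomorphism of $T^*M$ that agrees with $\widehat\psi_1$ on that set. So it sends $D^*_{g_1}M$ into $D^*_{g_2}M$, and Theorem \ref{thm:monotone} applies. If $f=1$, we apply it to the inverse as well.
\end{proof}

\subsection{Ellipsoids}

If $\lambda^p\ne0$ on $K$, every continuous odd map $\widetilde K\to\R^p$ has a zero. So we may impose any $p$ linear conditions on the functions $f_x$ of Lemma \ref{lem:equation}.

\begin{proof}[Proof of Corollary \ref{cor:ech}]
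Give $z_1^jz_2^k$ the weight $jb+ka$, and list the weights with repetitions as $w_0\le w_1\le\cdots$. By \cite{Hutchings11}, $c_p^{\mathrm{ECH}}(E(a,b))=w_p$, and the $p$-th ECH capacity of a disjoint union is the maximum of $\sum c^{\mathrm{ECH}}_{p_i}$ over $\sum p_i=p$. By Lemma \ref{lem:union} and Theorem \ref{thm:main}, it suffices to prove that $c_p(E(a,b))\ge w_p$. By scaling, it is enough to find a curve of area at least $w_p$ in every holomorphic $p$-sweepout of an ellipsoid $U\supset\overline{E(a,b)}$, with its standard complex structure.

Choose $x$ so that the Taylor coefficients of $f_x$ at $0$ vanish for the first $p$ monomials. Then a holomorphic function $F$ defining $C_x$ in $U$ has no monomial of weight less than $w_p$. Let $R(t_1,t_2)$ be the mean of $\log|F|$ over the torus $|z_j|=e^{t_j}$. This function is convex, and $R(t_1-sb,t_2-sa)\le C-sw_p$ as $s\to\infty$. Hence its right derivatives satisfy $b\,\partial_1R+a\,\partial_2R\ge w_p$. By Jensen's formula, $\partial_1R$ is the mean number of zeros of $F(\cdot,z_2)$ in the disk $|z_1|\le e^{t_1}$, and similarly for $\partial_2R$. The area of a holomorphic curve is the sum of the areas of its two projections, counted with multiplicity. Thus
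\[
\cA\bigl(C_x\cap\overline{E(a,b)}\bigr)=\int_0^1(b\,\partial_1R+a\,\partial_2R)\,d\theta\ge w_p,
\]
where the derivatives are evaluated at $\pi|z_1|^2=a\theta$, $\pi|z_2|^2=b(1-\theta)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bidisk}]
The zero sets of affine functions form a $2$-sweepout of the unit disk by chords, so $\omega_2\le2$. Since $c_2^{\mathrm{ECH}}(E(a,2a))=2a$, a real embedding forces $a\le2$.

On the other hand, Ramos \cite{Ramos} proved that the open Lagrangian bidisk is symplectomorphic to the interior of the toric domain whose moment image lies under the convex curve
\[
\bigl(2\sin\tfrac\theta2-\theta\cos\tfrac\theta2,\ \ 2\sin\tfrac\theta2+(2\pi-\theta)\cos\tfrac\theta2\bigr),\qquad0\le\theta\le2\pi .
\]
The tangent line at $\theta=2\pi/3$ is $2x+y=3\sqrt3$. So this domain contains $E(3\sqrt3/2,3\sqrt3)$.
\end{proof}

\subsection{Flat tori}

We close by recovering the lower bound in \cite[Theorem 1.1]{Sun}, which is the harder half of that theorem. Let $T^2=\R^2/\Lambda$ have area $a$, and let $\Lambda^*$ be the dual lattice. The structure $J_g$ is defined on all of $T^*T^2=\C^2/\Lambda\cong(\C^*)^2$. Choose $p$ points of $T^2$ at which no nonzero trigonometric polynomial with at most $p$ frequencies vanishes simultaneously. Generic points have this property.

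By Theorem \ref{thm:main} and rescaling, for large $R$ there is a real curve in $N_R$ that passes through these points, has a filling, and has area at most $(2\omega_p+o(1))R$. By Lemma \ref{lem:tube}(i), a subsequence converges as $R\to\infty$ to an invariant divisor $C$ through the points, with
\[
\cA(C\cap N_r)\le2\omega_p\,r\qquad\text{for all }r.
\]
By \eqref{eq:green} with $\chi=1$, we have $\int_Cdd^cu\le2\omega_p$. The standard K\"ahler form of $(\mathbb{CP}^1)^2$ has a potential on $(\C^*)^2$ of size $O(1+u)$. By Stokes' theorem, $C$ has finite area for that form. So $C$ is algebraic, by the theorems of Bishop and Chow \cite{Chirka}.

Being invariant, $C$ is the divisor of a real trigonometric polynomial $F$ whose frequencies lie in one coset of $\Lambda^*$ in $\frac12\Lambda^*$. The local equations converge, so a subsequence of the fillings converges to $\pm\sign F$. Hence $\sign F$ is $\Lambda$-periodic, and the coset is $\Lambda^*$ itself. The Newton polygon $P$ of $F$ is therefore a lattice polygon, symmetric about the origin, with at least $p+1$ lattice points.

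The integral of $\log|F(x+iy)|$ over $x\in T^2$ is $2\pi a\,h_P(y)+O(1)$, where $h_P$ is the support function of $P$. The Poincar\'e--Lelong and Cauchy formulas give $\cA(C\cap N_r)/r\to a\Per(P)$. Hence
\[
\omega_p(T^2)\ge\tfrac12\,a\Per(P).
\]
Since $a\Lambda^*$ is $\Lambda$ rotated by a right angle, this is Sun's lower bound. The central symmetry of his polygons is the symmetry $\sigma$.

\begin{thebibliography}{99}

\bibitem{AS} A. Abbondandolo and M. Schwarz, \emph{On the Floer homology of cotangent bundles}, Comm. Pure Appl. Math. 59 (2006).

\bibitem{Alexander} H. Alexander, \emph{Continuing $1$-dimensional subvarieties}, Math. Ann. 191 (1971).

\bibitem{Allard} W. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).

\bibitem{Beiner} G. Beiner, \emph{Infinite ECH capacities and Anosov flows}, arXiv:2606.28316.

\bibitem{Chirka} E. Chirka, \emph{Complex analytic sets}, Kluwer, 1989.

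\bibitem{CM} O. Chodosh and C. Mantoulidis, \emph{The $p$-widths of a surface}, Publ. Math. IH\'ES 137 (2023).

\bibitem{CL} K. Cieliebak and J. Latschev, \emph{The role of string topology in symplectic field theory}, CRM Proc. Lecture Notes 49, 2009.

\bibitem{CGHR} D. Cristofaro-Gardiner, M. Hutchings and V. G. B. Ramos, \emph{The asymptotics of ECH capacities}, Invent. Math. 199 (2015).

\bibitem{FR} B. Ferreira and V. G. B. Ramos, \emph{Symplectic embeddings into disk cotangent bundles}, arXiv:2110.02312.

\bibitem{Grauert} H. Grauert, \emph{On Levi's problem and the imbedding of real-analytic manifolds}, Ann. of Math. 68 (1958).

\bibitem{Gromov85} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).

\bibitem{Gromov88} M. Gromov, \emph{Dimension, non-linear spectra and width}, Lecture Notes in Math. 1317, Springer, 1988.

\bibitem{GS} V. Guillemin and M. Stenzel, \emph{Grauert tubes and the homogeneous Monge--Amp\`ere equation}, J. Differential Geom. 34 (1991).

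\bibitem{Guth} L. Guth, \emph{Minimax problems related to cup powers and Steenrod squares}, Geom. Funct. Anal. 18 (2009).

\bibitem{Hutchings11} M. Hutchings, \emph{Quantitative embedded contact homology}, J. Differential Geom. 88 (2011).

\bibitem{Hutchings22} M. Hutchings, \emph{An elementary alternative to ECH capacities}, Proc. Natl. Acad. Sci. USA 119 (2022).

\bibitem{Irie} K. Irie, \emph{Dense existence of periodic Reeb orbits and ECH spectral invariants}, J. Mod. Dyn. 9 (2015).

\bibitem{IMN} K. Irie, F. C. Marques and A. Neves, \emph{Density of minimal hypersurfaces for generic metrics}, Ann. of Math. 187 (2018).

\bibitem{KKK} J. Kim, S. Kim and M. Kwon, \emph{Remarks on the systoles of symmetric convex hypersurfaces and symplectic capacities}, arXiv:2005.12046.

\bibitem{King} J. King, \emph{The currents defined by analytic varieties}, Acta Math. 127 (1971).

\bibitem{Lee} J. Lee, \emph{Family Gromov--Witten invariants for K\"ahler surfaces}, Duke Math. J. 123 (2004).

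\bibitem{LS} L. Lempert and R. Sz\H{o}ke, \emph{Global solutions of the homogeneous complex Monge--Amp\`ere equation and complex structures on the tangent bundle of Riemannian manifolds}, Math. Ann. 290 (1991).

\bibitem{LMN} Y. Liokumovich, F. C. Marques and A. Neves, \emph{Weyl law for the volume spectrum}, Ann. of Math. 187 (2018).

\bibitem{LiuWang} C. Liu and Q. Wang, \emph{Symmetrical symplectic capacity with applications}, arXiv:1011.5291.

\bibitem{MN17} F. C. Marques and A. Neves, \emph{Existence of infinitely many minimal hypersurfaces in positive Ricci curvature}, Invent. Math. 209 (2017).

\bibitem{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, second edition, Amer. Math. Soc., 2012.

\bibitem{McDuffSiegel} D. McDuff and K. Siegel, \emph{Symplectic capacities, unperturbed curves and convex toric domains}, Geom. Topol. 28 (2024).

\bibitem{Ramos} V. G. B. Ramos, \emph{Symplectic embeddings and the Lagrangian bidisk}, Duke Math. J. 166 (2017).

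\bibitem{Shiffman} B. Shiffman, \emph{On the continuation of analytic curves}, Math. Ann. 184 (1970).

\bibitem{ST} B. Siebert and G. Tian, \emph{On the holomorphicity of genus two Lefschetz fibrations}, Ann. of Math. 161 (2005).

\bibitem{Sun} A. Sun, \emph{Widths of two-dimensional tori and their finite quotients}, arXiv:2611.41775.

\bibitem{Talipov} T. Talipov, \emph{On filtration formula and nodal sets in min-max theory}, arXiv:2609.37769.

\bibitem{Welschinger} J.-Y. Welschinger, \emph{Invariants of real symplectic $4$-manifolds and lower bounds in real enumerative geometry}, Invent. Math. 162 (2005).

\bibitem{Wilkie} A. Wilkie, \emph{Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function}, J. Amer. Math. Soc. 9 (1996).

\bibitem{Wormleighton} B. Wormleighton, \emph{Algebraic capacities}, arXiv:2006.13296.

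\end{thebibliography}

\end{document}
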